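\documentclass[pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tS}{\tilde S}
\newcommand{\tG}{\tilde G}
\newcommand{\tR}{\tilde R}
\newcommand{\Op}{O_\prec}

\begin{document}

\title{Chaos in Fermionic Few--Body Systems down to the \AA berg Border}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $m$ fermions in $l\to\infty$ orbitals, governed by a random mean field and a weak random $k$--body interaction with $k<m<2k$, have Wigner--Dyson spectral fluctuations in the central part of the spectrum. It suffices that the interaction matrix elements exceed the spacing of directly coupled states by an arbitrarily small power of $l$. This establishes the chaotic side of the criterion of \AA berg and of Jacquod and Shepelyansky with the predicted exponent, in particular for three fermions with a two--body force. All correlations between many--body matrix elements are kept. The eigenfunctions are fractal, and we determine their dimension. The proof shows that in ever narrower energy windows the covariance of the interaction stays close to that of the Gaussian Orthogonal Ensemble.
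\end{abstract}

\maketitle

\section{Introduction}

The levels of complex atoms and nuclei fluctuate like the eigenvalues of the Gaussian Orthogonal Ensemble (GOE). Their Hamiltonians, however, consist of a mean field and a few--body interaction and contain far fewer independent parameters than a GOE matrix. The embedded ensembles~\cite{Mon75} model that situation. Do they have GOE statistics, and how strong must the interaction be to overcome the mean field?

Papenbrock, Pluha\v r, Tithof and Weidenm\"uller~\cite{Pap11} argued that the $k$--body ensemble is chaotic for every $k\ge2$. They used an analogy to the metal--insulator transition and a criterion of Levitov~\cite{Lev90}. Their argument is not a proof. It treats the correlations between matrix elements qualitatively, and it leaves open the case of non--degenerate orbitals. For degenerate orbitals and $2k>m$, GOE statistics had also been obtained by a non--rigorous supersymmetry calculation~\cite{Ben01} (see, however, Ref.~\cite{Sre02}). With a mean field, \AA berg~\cite{Abe90}, Shepelyansky and Sushkov~\cite{She97}, and Jacquod and Shepelyansky~\cite{Jac97} proposed that chaos sets in when the matrix elements exceed the spacing of \emph{directly coupled} states. That spacing is much larger than the many--body level spacing. The criterion rests on perturbative estimates and on numerical data.

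Rigorous results concern neighboring problems. A diagonal matrix plus a weak GOE matrix (the Rosenzweig--Porter model) has GOE statistics~\cite{LSY} together with non--ergodic eigenfunctions~\cite{Kra15,vSW}. Universality theorems for correlated matrices~\cite{AEK,EKS} require a covariance that is bounded below by that of the GOE, whereas the covariance of an embedded ensemble vanishes in almost all directions. The recent results on band matrices~\cite{YY25} and on the Anderson model~\cite{YY26} concern independent random entries. For the Sachdev--Ye--Kitaev model there is a local law on scales far above the level spacing~\cite{BC26}. We know of no published proof of GOE statistics for a fermionic embedded ensemble with $k<m$, with or without mean field; see also Ref.~\cite{UR26}.

In this paper we give such a proof for $k<m<2k$, with a mean field and down to the predicted border. We switch the interaction on gradually and follow the resolvent along a characteristic, as in Refs.~\cite{vSW,YY25,YY26}. The operator whose gap we need at the start is the saturated self--energy operator of Ref.~\cite{AEK}. The use of the norm of the covariance to suppress cross--linked contractions is taken from Ref.~\cite{BBH}. Our main step is an estimate for the difference between the covariance of the interaction and that of the GOE. We show that this difference stays small when the energy window is narrowed, until the window holds so few levels that the interaction can be replaced by a GOE matrix.

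\section{Embedded Ensemble with Mean Field (EGOE($1+k$))}

We fix integers $k<m<2k$ and put $r=m-k$. The orbital energies $\varepsilon_1,\dots,\varepsilon_l$ are independent and uniform on $[-1,1]$. For a set $\alpha$ of orbitals, $E_\alpha$ is the sum of its energies and $A^\dag_\alpha$ the ordered product of its creation operators. Sets of $m$, $k$ and $r$ orbitals are denoted by $\mu,\nu$, by $\alpha,\beta$, and by $x,x'$, respectively. On the space of $m$--body Slater determinants, of dimension $N=\binom lm$, we consider
\be
H=H_{\rm mf}+V,\qquad H_{\rm mf}|\mu\rangle=E_\mu|\mu\rangle,\qquad V=U\sum_{\alpha,\beta}v_{\alpha\beta}A^\dag_\alpha A_\beta .
\ee
The $v_{\alpha\beta}=v_{\beta\alpha}$ are otherwise independent centered Gaussian variables with variance $1+\delta_{\alpha\beta}$, independent of the energies. Thus $V/U$ is the EGOE($k$) of Ref.~\cite{Pap11}. A determinant is directly coupled to about $l^k$ others, so the predicted border is $U\sim l^{-k}$. We fix $0<\kappa\le1/2$ and assume
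\be\label{range}
l^{-k+\kappa}\le U\le l^{-k/2-\kappa}.
\ee
The golden--rule width is of order $\Gamma=U^2l^k$ and contains about $n_c=\Gamma l^k$ directly coupled states. With $\delta_0=l^{-\kappa}$, the numbers $\Gamma$, $1/n_c$ and $1/l$ are all at most $\delta_0^2$. Let $\rho_n$ be the density of $\varepsilon_1+\dots+\varepsilon_n$. We write $X\prec Y$ if for all $\epsilon,n>0$ and large $l$ we have $X\le N^\epsilon Y$ with probability at least $1-N^{-n}$.

\medskip\noindent
{\bf Theorem.} {\it Assume Eq.~(\ref{range}), and let $I$ be a compact subinterval of $(m-2k,\,2k-m)$.

(i) For every $E\in I$, every $n$ and every continuous function $O$ of compact support, the eigenvalues $\lambda_i$ of $H$ obey
\be
\lim_{l\to\infty}\Ex\sum_{i_1,\dots,i_n\ {\rm distinct}}O\big(N\rho_m(E)(\lambda_{i_1}-E),\dots,N\rho_m(E)(\lambda_{i_n}-E)\big)=\int O\,R_n^{\rm GOE},
\ee
where $R_n^{\rm GOE}$ is the bulk $n$--level correlation function of the GOE at unit mean spacing.

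(ii) Simultaneously for all normalized eigenfunctions $\psi$ with eigenvalue $\lambda\in I$ and all $\mu$,}
\be\label{eigf}
|\psi_\mu|^2\prec\frac1{N(|E_\mu-\lambda|+\Gamma)},\qquad \frac1{N\Gamma}\prec\sum_\mu|\psi_\mu|^4\prec\frac1{N\Gamma}.
\ee

{\it Conventions.} We fix $E\in I$; all estimates are uniform in $E$. We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_p$ for the Schatten norms, and $\tau(X)=\tr X/N$. For positive matrices, $\prec$ refers to quadratic forms. The signs $\lesssim$ and $\asymp$ hide constants and may fail with probability $N^{-n}$, for every $n$. All our random quantities have polynomial bounds, so that $\prec$ passes to conditional expectations and holds simultaneously for polynomially many parameter values. The exponent $C$ in $K^C$ is a numerical constant that may change from line to line.

We regard matrices as vectors with the Hilbert--Schmidt product. The map $X\mapsto AXB^T$ is then $A\otimes B$, and $|X)(X|$ is a map of rank one. Norms of maps refer to this product unless stated otherwise. With $\cA X=\sum_\beta A_\beta XA^\dag_\beta$, which takes $m$--body to $r$--body matrices, the second moment is
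\be
S(X)=\Ex\,VXV=U^2\cA^*\cA X+S_2(X),\qquad S_2(X)=U^2\sum_{\alpha,\beta}A^\dag_\alpha A_\beta XA^\dag_\alpha A_\beta .
\ee
The map $S_2$ connects each pair $(\mu,\nu)$ with a bounded number of pairs, so $\|S_2\|\lesssim U^2$. On diagonal matrices it is multiplication by $c_mU^2$, where $c_m=\binom mk$.

We use three standard inequalities. For independent standard Gaussian variables $\xi_a$ and $2\le p\le\infty$, the noncommutative Khintchine inequality~\cite{LP86} gives
\be\label{Kh}
\Big\|\sum_a\xi_aX_a\Big\|_p\prec\Big\|\sum_aX_aX_a^*\Big\|_{p/2}^{1/2}+\Big\|\sum_aX_a^*X_a\Big\|_{p/2}^{1/2}.
\ee
By the Maurey--Pisier inequality~\cite{Pis86}, the moments of $\|F(\xi)-\Ex F\|_p$ are bounded by those of $\frac\pi2\|\sum_a\xi_a'\partial_aF(\xi)\|_p$, with $\xi'$ an independent copy of $\xi$. Hence any non--random $\prec$ bound for the right side of Eq.~(\ref{Kh}) with $X_a=\partial_aF$ also bounds $\|F-\Ex F\|_p$. We refer to this as \emph{concentration}. Finally, independent matrices $0\le L_j\le B$ obey the Bernstein inequality~\cite{Tro12}, $\|\sum_j(L_j-\Ex L_j)\|\prec B+(B\|\sum_j\Ex L_j\|)^{1/2}$.

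\section{Energy Shell}

We first collect the properties of the mean field. For $1\le n\le m$, simultaneously in $t$ and $\eta>0$,
\be\label{count}
\#\{\text{sets of $n$ orbitals with energy in }[t-\eta,t+\eta]\}\prec1+\eta l^n .
\ee
To see this, expand a moment of the left side and add the sets one at a time. A set with $j\ge1$ new orbitals can be chosen in $O(l^j)$ ways and lies in the window with conditional probability at most $\eta$. A set without new orbitals can be chosen in $O(1)$ ways.

Let $f_n(t)=\int\rho_n(u)\,du/(u-t-i0)$. For $n\ge2$ this function is bounded and H\"older continuous with exponent $1/2$. We define $g=f_m(E)$ and the diagonal matrices
\be
\sigma_x=\frac\Gamma{k!}f_k(E-E_x),\qquad Y_\mu=(\cA^*\sigma)_\mu=\sum_{x\subset\mu}\sigma_x,\qquad M(\eta)=(H_{\rm mf}-E-i\eta-Y)^{-1}.
\ee
Since $|E-E_x|\le|E|+r$ stays below $k$, we have $\im\sigma_x\asymp\Gamma$ and $|\sigma_x|\lesssim\Gamma$ for all $x$. The same then holds for $Y_\mu$.

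\medskip\noindent
{\bf Lemma 1.} {\it For $0\le\eta\le2\Gamma$ we have $U^2(\cA M)_x=\sigma_x+\Op(\Gamma\delta_0)$ and $\tau(M)=g+\Op(\delta_0)$.}

{\it Proof.} Condition on the energies in $x$ and put $t=E-E_x$. For $\alpha$ disjoint from $x$, the term $\varphi_\alpha=U^2M_{x\cup\alpha}$ obeys $|\varphi_\alpha|\lesssim U^2/(|E_\alpha-t|+\Gamma)$. Expand the $2n$th absolute moment of $\sum_\alpha(\varphi_\alpha-\Ex\varphi_\alpha)$. A term vanishes if one set is disjoint from all others, so there are at most $n$ clusters of overlapping sets. Order each cluster so that every set but the first meets an earlier one. Summing and integrating over a set with $j$ new orbitals gives $O(\Gamma\ln l)$ for $j=k$, $O(\Gamma l^{-1}\ln l)$ for $0<j<k$, and $O(\Gamma/n_c)$ for $j=0$. The fluctuation is thus $\prec\Gamma\delta_0$.

For the mean we integrate first over one energy $u$ in $\alpha$. Let $t'$ be $t$ minus the other energies in $\alpha$, and let $u_0$ be the point of $[-1,1]$ closest to $t'$. Replacing $Y(u)$ by $Y(u_0)$ changes $\int du/(u-t'-i\eta-Y(u))$ by at most a constant times $\int\Gamma|u-t'|^{1/2}(|u-t'|+\Gamma)^{-2}du\lesssim\Gamma^{1/2}$. The remaining integral is a logarithm. It differs from its boundary value at $t'+i0$ by $\lesssim\sum_\pm(\Gamma/|t'\pm1|)^{1/2}$. Since $t'$ has a bounded density, $\Ex\varphi_\alpha=U^2(f_k(t)+O(\Gamma^{1/2}))$. This proves the first claim. The same argument with sets of $m$ orbitals proves the second. $\square$

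\medskip
Put $\cK=U(|M(0)|^{1/2}\otimes|M(0)|^{1/2})\cA^*$. The map $F=\cK^*\cK$ acts on $r$--body matrices and describes successive collisions on the energy shell.

\medskip\noindent
{\bf Lemma 2.} {\it $F$ has one eigenvalue $1+\Op(\delta_0)$. Its eigenvector $e$ is diagonal and lies within $\Op(\delta_0)$ of $\im\sigma/\|\im\sigma\|_2$. All other eigenvalues are at most $1-c$, with a constant $c>0$.}

{\it Proof.} Write $M=M(0)$ and note that $\im M=|M|^2\im Y$. Acting on $|x\rangle\langle x'|$, the map $F$ preserves the sets $x\setminus x'$ and $x'\setminus x$. If these are not empty, we use the Schur test with weights $(\im\sigma_x\im\sigma_{x'})^{1/2}$. At least one $r$--subset of $x\cup\alpha$ does not contain $x\setminus x'$. By Schwarz's inequality and Lemma 1, the weighted row sum is therefore at most
\[
(1-c)U^2\sum_\alpha|M_{x\cup\alpha}M_{x'\cup\alpha}|(\im Y_{x\cup\alpha}\im Y_{x'\cup\alpha})^{1/2}\le(1-c)(1+\Op(\delta_0))(\im\sigma_x\im\sigma_{x'})^{1/2}.
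\]
On diagonal matrices, $F_{xx'}=U^2\sum_{\mu\supset x\cup x'}|M_\mu|^2$ and $(F\im\sigma)_x=(1+\Op(\delta_0))\im\sigma_x$. For real $\phi_x=u_x\im\sigma_x$ this gives
\be\label{dir}
(1+\Op(\delta_0))\|\phi\|_2^2-(\phi,F\phi)=\tfrac12\sum_{x,x'}F_{xx'}\im\sigma_x\im\sigma_{x'}(u_x-u_{x'})^2\gtrsim U^2(u,Lu).
\ee
Here $L$ is the Laplacian of the multigraph that joins disjoint sets $x,x'$ once for every $\mu\supset x\cup x'$ with $|E_\mu-E|\le\Gamma$. Since $U^2n_c=\Gamma^2$, it remains to show that $L\gtrsim n_c$ on the complement of the constants.

Divide the orbitals into $2r+1$ blocks $J$ of nearly equal size. Let $L^J$ retain the edges for which $\mu$ has exactly one orbital $j$ in $J$, with $j\notin x\cup x'$. Then $(2r+1)L\ge\sum_JL^J$. Given the energies outside $J$, the matrix $L^J$ is a sum over $j\in J$ of independent positive matrices. By Eq.~(\ref{count}) their norms are $\prec1+\Gamma l^{k-1}$, and their means add up to a matrix of norm $\lesssim n_c$. By Bernstein's inequality, $L^J$ differs from its conditional mean by $\Op(n_c\delta_0)$.

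Put $n_0=k-r$ and $a=(n_0-|E|)/2>0$. Let $x,x'$ be disjoint, avoid $J$, and obey $|E_x+E_{x'}|\le a$. There are $\gtrsim l^{n_0-1}$ ways to choose $n_0-1$ further orbitals outside $J$ with energies within $a/(4n_0^2)$ of $(E-E_x-E_{x'})/n_0$. For each choice and each $j\in J$, the set $\mu$ is on shell with probability $\Gamma$. The mean weight of the edge is thus $\gtrsim\Gamma l^{n_0}=n_c/l^r$. Every pair $x,x'$ avoids some block, and dropping the condition of disjointness costs $O(n_c/l)$ in norm.

It therefore suffices that the simple graph with edges $|E_x+E_{x'}|\le a$ has a gap $\gtrsim l^r$. Divide $[-r,r]$ into an even number of equal intervals of length at most $a/2$. Each contains $\gtrsim l^r$ of the energies $E_x$. Each is completely joined to its mirror image and to the neighbors of that image. These finitely many complete bipartite graphs form a connected pattern, which gives the gap. $\square$

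\medskip\noindent
{\bf Lemma 3.} {\it Let $2\le K\le\delta_0^{-1/2}$, $\theta=1-1/K$ and $0\le\eta_1,\eta_2\le K^{-1/4}\Gamma$. Put $Q_0=U^2\cA(M(\eta_1)\otimes M^\#(\eta_2))\cA^*$, where $M^\#$ is $M$ or $\bar M$, and $\cL=(1-\theta Q_0)^{-1}$. Then $\|\cL\|\lesssim K$, and $|(\phi,\cL\phi)|\prec K^{1/2}\|\phi\|_2^2$ for $\phi\perp\im\sigma$.}

{\it Proof.} We have $Q_0=\cK^*\Xi\cK$ with $\Xi$ diagonal and $\|\Xi\|\le1$. Hence $\|Q_0\|\le\|F\|$, which gives the first bound. Now let $\eta_1=\eta_2=0$, and call the inverse $\cL_0$ in that case. For $M^\#=\bar M$, the map $Q_0$ equals $F$ on diagonal matrices and has norm at most $1-c$ on their complement, which it preserves. Thus $\cL_0$ and $\cL_0^*$ are bounded on $e^\perp$.

For $M^\#=M$ we claim that $\|Q_0\|\le1-c'$. The second $\eta$--derivative of $U^2\cA M$ is $\prec1/\Gamma$ by Eq.~(\ref{count}). Lemma 1 and a difference quotient with step $\Gamma\delta_0^{1/2}$ therefore give $U^2\cA(M^2)=\Op(\delta_0^{1/2})$. So $\|Q_0{\bf1}\|_2\prec\delta_0^{1/2}\|{\bf1}\|_2$ for the $r$--body unit matrix ${\bf1}$. If $\|Q_0\|$ were close to one, both leading singular vectors would be close to multiples of $e$ by Lemma 2. That is impossible, because $|(e,{\bf1})|\gtrsim\|{\bf1}\|_2$.

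Restoring $\eta_1,\eta_2$ changes $\theta Q_0$ by a map $\mathcal E$ of norm $\lesssim K^{-1/4}$. The second bound follows from $\cL=\cL_0+\cL_0\mathcal E\cL_0+\cL_0\mathcal E\cL\mathcal E\cL_0$ and from $|(e,\phi)|\prec\delta_0\|\phi\|_2$. $\square$

\section{Change of Scale}

Let $V_t$ be the matrix Brownian motion with $V_1=V$. At \emph{level} $s\in(0,1]$ a fraction $s$ of the variance has not yet been added. We put
\be
\begin{gathered}
H_s=H_{\rm mf}+V_{1-s},\qquad G_s(\eta)=(H_s-E-i\eta-sY)^{-1},\qquad \zeta=s\Gamma,\qquad d=N\zeta,\\
\Lambda=|H_s-E|+\zeta,\qquad\Lambda_\eta=\Lambda+\eta,\qquad[X]_s=s\Lambda^{-1/2}X\Lambda^{-1/2}.
\end{gathered}
\ee
The window at level $s$ has width $\zeta$ and contains about $d$ eigenvalues. Equation~(\ref{Kh}) shows that $\|H_s\|\lesssim1$. Given $H_s$, we write an independent copy of $\sqrt s\,\Lambda^{-1/2}V\Lambda^{-1/2}$ as $\sum_a\xi_ab_a$, with real symmetric $b_a$. We put $\tS(X)=\sum_ab_aXb_a$, that is, $\tS=\sum_ab_a\otimes b_a$. We denote by $q\ge1/d$ a $\prec$ bound for the norm of the Gram matrix $(\tr b_ab_{a'})$, so that
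\be\label{gram}
\sum_a|\tr b_aX|^2\prec q\|X\|_2^2 .
\ee
We shall propagate the conditions
\begin{align}
&\tau(\Lambda^{-1})\prec1,\qquad S(\Lambda_\eta^{-1})\prec\Gamma\Lambda_\eta/(\zeta+\eta)\quad\text{for }\eta\ge0,\tag{A}\\
&|\tau(G_s(\eta))-g|+\|[S(G_s(\eta))-Y]_s\|\prec\delta\quad\text{for }0\le\eta\le2\zeta.\tag{B}
\end{align}
At $s=1$, Eq.~(\ref{count}) gives $S(\Lambda^{-1})\prec\Gamma$ and (A), and Lemma 1 gives (B) with $\delta=\delta_0$. Each entry of $V$ is a sum of boundedly many $\pm Uv_{\alpha\beta}$. The Gram norm at $s=1$ is therefore at most a constant times
\be
U^2\max_\alpha\sum_x\Lambda_{x\cup\alpha}^{-2}\prec U^2\Gamma^{-2}(1+\Gamma l^r)=1/n_c+l^{r-k},
\ee
and we may take $q=\delta_0^2$. This estimate needs $m<2k$.

Condition (A) implies
\be\label{cons}
\|\tS(1)\|\prec1,\qquad\tr\Lambda^{-2}\prec N/\zeta,\qquad\sum_a\tr b_a^2=s\tr\Lambda^{-1}S(\Lambda^{-1})\prec d .
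\ee
The first bound also controls $\tS$ in operator norm and in Hilbert--Schmidt norm. For the last, write $\Lambda^{-1}\asymp\sum_\eta(\zeta+\eta)\Lambda_\eta^{-2}$, where $\zeta+\eta$ doubles from term to term. Since $S$ is self--adjoint, we may apply (A) to the factor with the larger $\eta$. Each of the $O(\ln^2N)$ terms is then $\prec s\Gamma\tr\Lambda^{-1}$.

\subsection{One step}

\noindent
{\bf Lemma 4.} {\it Let $X$ be a real symmetric centered Gaussian matrix, independent of $H_s$, with $\Ex X\Lambda_\eta^{-1}X\prec\zeta\Lambda_\eta/(\zeta+\eta)$ for all $\eta\ge0$. Then, simultaneously for all matrices $Z$ with $\|Z-E-i\eta\|\lesssim\zeta$ and $\pm\im Z\ge\zeta_*>0$,}
\be
\|\Lambda_\eta^{1/2}(H_s+X-Z)^{-1}\Lambda_\eta^{1/2}\|\prec(\zeta+\eta)/\zeta_* .
\ee

{\it Proof.} Put $\eta_1=\eta+N^\epsilon\zeta$, $z_1=E+i\eta_1$ and $G_*=(H_s+X-z_1)^{-1}$. By Eq.~(\ref{Kh}), $\|\Lambda_{\eta_1}^{-1/2}X\Lambda_{\eta_1}^{-1/2}\|\prec N^{-\epsilon/2}$. The Neumann series gives $\|\Lambda_{\eta_1}^{1/2}G_*\Lambda_{\eta_1}^{1/2}\|\lesssim1$. The resolvent $G$ in question equals $G_*+G_*(Z-z_1)G_*+G_*(Z-z_1)G(Z-z_1)G_*$. Since $\|G\|\le1/\zeta_*$, the norm is $\lesssim1+\eta_1/\zeta_*$. $\square$

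\medskip
Primes refer to a later level $s'\le s$. From $\im Y\asymp\Gamma$ and $\|Y\|\lesssim\Gamma$ we get $\im G_{s'}(\eta)\gtrsim(\zeta'+\eta)(\Lambda_\eta')^{-2}$. Hence
\be\label{dyad}
(\Lambda'_\eta)^{-1}\lesssim\sum_{\eta'\ge\eta}\im G_{s'}(\eta'),
\ee
where $\zeta'+\eta'$ doubles from term to term and there are $O(\ln N)$ terms. Under (A), Lemma 4 then yields
\be\label{comp}
(\zeta'+\eta)(\Lambda'_\eta)^{-1}\prec(\zeta+\eta)\Lambda_\eta^{-1},\qquad\text{and so}\quad\|[X]_{s'}\|\prec\|[X]_s\| .
\ee
We put $\tG=\Lambda^{1/2}G_{s'}(\eta)\Lambda^{1/2}$ and $\tG_0=\Lambda^{1/2}G_s(\eta)\Lambda^{1/2}$. In the rest of this Section, $\Ex$ averages over the increment $H_{s'}-H_s$. For $s'=s/K$, Lemma 4 and Eq.~(\ref{dyad}) give
\be\label{Phi}
\Phi:=\Lambda^{1/2}(\Lambda')^{-1}\Lambda^{1/2}\prec\hat\Phi:=1+\sum_{\eta<\zeta}\im\tG(\eta),\qquad\|\hat\Phi\|\prec K .
\ee
With $\theta=1-s'/s$ we have $\partial_a\tG=-\sqrt\theta\,\tG b_a\tG$. Thus $\partial_a\hat\Phi$ is a sum of $O(\ln N)$ terms $Xb_aX'$ with $\|X\|,\|X'\|\prec K$.

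Cross--linked contractions are controlled by
\be\label{cross}
\Big\|\sum_c\tS(Xb_cX')\tS(Xb_cX')^*\Big\|\prec q^2\|X\|^2\|X'\|^2 .
\ee
Indeed, for a unit vector $u$ we have $\langle u|\tS(Xb_cX')|\nu\rangle=\tr b_cX'\tS(|\nu\rangle\langle u|)X$. We sum the square over $c$ with Eq.~(\ref{gram}), and use $\sum_\nu\|\tS(|\nu\rangle\langle u|)\|_2^2=\sum_{a,a'}\tr(b_ab_{a'})\langle u|b_ab_{a'}|u\rangle\prec q\|\tS(1)\|$.

\medskip\noindent
{\bf Lemma 5.} {\it Assume (A) and (B) at level $s$, and let $K\ge2$ be such that $K^C(\delta+\sqrt q)\le N^{-c}$ for some $c>0$. Let $0\le s'\le s$, $0\le\eta\le\zeta$ and $\zeta'+\eta\ge\zeta/K$. Put $T(\Delta)=\tS(\tG_0\Delta\tG_0)$. Suppose that, with respect to the operator norm of $\Delta$, the map $(1-\theta T)^{-1}$ has norm $\prec\Theta$ for all $0\le\theta\le1-s'/s$, where $1\le\Theta\le K$. Then}
\be\label{one}
\|\Ex\tG-\tG_0\|+\|\tS(\tG)-[Y]_s\|+|\tau(G_{s'}(\eta))-g|\prec\delta':=\Theta(\delta+K^Cq).
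\ee
{\it If the hypotheses hold for $s'=s/K$ and all $\eta\le\zeta$, then (A) and (B) hold at level $s'$ with $\delta'$. Moreover, for every $\varrho\ge0$ that is independent of the increment,}
\be\label{weg}
\|\Ex\hat\Phi\|\prec1,\qquad\tr\varrho\,\Phi\prec\tr\varrho .
\ee

{\it Proof.} We have $\tG^{-1}=\tG_0^{-1}+\sqrt\theta\sum_a\xi_ab_a+\theta[Y]_s$, with $\|\tG\|\prec K$ and $\|\tG_0\|\prec1$. Gaussian integration by parts gives
\[
\Ex\tG=\tG_0+\theta\tG_0\,\Ex\big(\tS(\tG)-[Y]_s\big)\tG .
\]
By concentration and Eq.~(\ref{cross}), $\|\tS(\tG)-\tS(\Ex\tG)\|\prec K^Cq$. With $\Delta=\tS(\Ex\tG)-[Y]_s$ we obtain $\Ex\tG=\tG_0+\theta\tG_0\Delta\,\Ex\tG+\Op(K^Cq)$. We iterate once, apply $\tS$ and use (B):
\[
(1-\theta T)\Delta=\Op(\delta+K^Cq+K^C\|\Delta\|^2).
\]
Given $H_s$, the matrix $\Delta$ is non--random and continuous in $\theta$, and it is $\Op(\delta)$ at $\theta=0$. Hence $\|\Delta\|\prec\delta'$, which bounds the first two terms of Eq.~(\ref{one}). The mean of $\tau(G_{s'})=\tau(\Lambda^{-1}\tG)$ is $g+\Op(\delta')$. By Eqs.~(\ref{gram}) and (\ref{cons}) its fluctuation is $\prec K^2(q/d)^{1/2}\le K^2q$. This proves Eq.~(\ref{one}), and Eq.~(\ref{comp}) turns it into (B) at level $s'$.

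The bound on $\Ex\hat\Phi$ follows from Eq.~(\ref{one}). The fluctuation of $\tr\varrho\,\hat\Phi$ is $\prec K^2\sqrt q\,\|\varrho\|_2$, which completes Eq.~(\ref{weg}). The choice $\varrho=\Lambda^{-1}$ gives the first part of (A). For the second part, the terms with $\eta'\ge\zeta$ in Eq.~(\ref{dyad}) are $\prec\Lambda_\eta^{-1}$. The others occur only for $\eta<\zeta$ and obey $S(\im G_{s'})\prec\Gamma\Lambda/\zeta$ by Eq.~(\ref{one}). Therefore $S((\Lambda'_\eta)^{-1})\prec\Gamma\Lambda_\eta/(\zeta+\eta)$, and Eq.~(\ref{comp}) finishes the proof. $\square$

\subsection{Distance from the GOE}

Let $W$ be a GOE matrix with variances $(1+\delta_{\mu\nu})/N$. We define
\be
\ell(\phi)=\frac{\tr(\phi\im\sigma)}{\tr\im\sigma},\qquad y=c_m\ell(\sigma),\qquad w=\frac{\im y}{\im g}\asymp\Gamma,\qquad R_{\mu\nu\mu'\nu'}=\Ex V_{\mu\nu}V_{\mu'\nu'}-w\,\Ex W_{\mu\nu}W_{\mu'\nu'} .
\ee
Grouping the four indices into pairs turns $R$ into a real symmetric matrix in one of two ways. The \emph{covariance form} is $(\mu\nu|\mu'\nu')$. The other two groupings both give the \emph{scattering form}, which is the map $R(X)=S(X)-w\tau(X)-wX^T/N$. Let $\tR=s(\Lambda^{-1/2})^{\otimes4}R$, and let $\|\tR\|_p$ be the larger of the norms of its two forms. The GOE part of $\tR$ has norm $\lesssim1/d$ in the covariance form. In the scattering form it equals
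\be
\tS_0=\frac{sw}N|\Lambda^{-1})(\Lambda^{-1}|
\ee
up to a map of norm $\lesssim1/d$.

{\it First step.} We go from $s=1$ to $s'=1/K_0$. Here $K_0$ is a fixed power of $l$, so small that $K_0^C\delta_0\le1/K_0$ for all exponents $C$ below. We check the hypothesis of Lemma 5 with $\Theta=K_0$. By Schwarz's inequality and Lemma 1, the map $X\mapsto S(MXM)$ has norm at most $1+\Op(\delta_0)$ with respect to $\|(\im Y)^{-1/2}X(\im Y)^{-1/2}\|$, because $|M|^2\im Y\le\im M$. The map $T^n$ consists of $n-1$ such maps, preceded by $\Delta\mapsto S(\Lambda^{-1/2}\tG_0\Delta\tG_0\Lambda^{-1/2})$ and followed by $[\,\cdot\,]_1$. The first has norm $\prec\Gamma$ and the last has norm at most $1/\Gamma$. The geometric series is therefore $\prec K_0$, and Lemma 5 applies.

Put $\cJ=U(\Lambda^{-1/2}\otimes\Lambda^{-1/2})\cA^*$ and $Q(X,X')=\cJ^*(X\otimes X')\cJ$. Then $\cJ\cJ^*=\tS+O(1/n_c)$ and $\|\cJ\|\prec1$. Let each of $\tG_1,\tG_2$ be a matrix $\tG(\eta)$, its complex conjugate, or a fixed matrix of norm $\prec1$. The derivatives of $Q(\tG_1,\tG_2)$ are sums of terms $\cJ^*(Xb_aX'\otimes X'')\cJ$ and of the same with the factors exchanged. Up to a factor $K_0^C$, the sums in Eq.~(\ref{Kh}) are bounded by terms of the type
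\[
\Big\|\sum_a(b_aX'\otimes1)\cJ\cJ^*(X'^*b_a\otimes1)\Big\|\prec\Big\|\sum_c\tS(X'b_cX'^*)\otimes b_c\Big\|+K_0^C/n_c\prec K_0^C\delta_0^2 .
\]
The last step uses Schwarz's inequality and Eq.~(\ref{cross}). Hence $Q(\tG_1,\tG_2)$ is within $\Op(K_0^C\delta_0)$ of its mean.

Now let $\tG_1=\tG(\eta_1)$ and $\tG_2=\tG^\#(\eta_2)$ as in Lemma 3, and let $\tG_{0,1},\tG_{0,2}$ be their initial values. Integration by parts and Eq.~(\ref{one}) give
\[
\Ex\,\tG_1\otimes\tG_2=\tG_{0,1}\otimes\tG_{0,2}+\theta\,\Ex(\tG_{0,1}\otimes\tG_2)\,\tS\,(\tG_1\otimes\tG_2)+\Op(K_0^C\delta_0).
\]
We multiply by $\cJ^*$ and $\cJ$ and use concentration. The result is $(1-\theta Q_0)\Ex Q=Q_0+\Op(K_0^C\delta_0)$, that is, $Q(\tG_1,\tG_2)=(\cL-1)/\theta+\Op(K_0^C\delta_0)$.

By Lemma 4 and Eq.~(\ref{dyad}), $\Phi\prec K_0^{1/4}+\sum_{\eta<K_0^{-1/4}\Gamma}\im\tG(\eta)$. We insert this twice into $Q(\Phi,\Phi)$. We have $\|Q(1,1)\|\prec1$, and $\|Q(\im\tG,1)\|+\|Q(1,\im\tG)\|\prec1$ by concentration and Eq.~(\ref{one}). Lemma 3 bounds the remaining terms. Thus $(\phi,Q(\Phi,\Phi)\phi)\prec K_0^{1/2}\|\phi\|_2^2$ for all real $\phi\perp\im\sigma$.

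For any $\phi$, the matrix $\phi-\ell(\phi){\bf1}$ is orthogonal to $\im\sigma$ and has norm $\lesssim\|\phi\|_2$. Since $\cA^*{\bf1}=c_m$, the map $\cJ'=\sqrt{s'}\,U(\Lambda'^{-1/2}\otimes\Lambda'^{-1/2})\cA^*$ obeys
\be\label{eth}
\big\|\cJ'\phi-\sqrt{s'}\,Uc_m\ell(\phi)\Lambda'^{-1}\big\|_2\prec K_0^{-1/4}\|\phi\|_2 .
\ee
Lemma 1 gives $\tr\im\sigma=U^2c_mN(\im g+\Op(\delta_0))$, and hence $NU^2c_m^2\|\ell\|^2=w(1+\Op(\delta_0))$. It follows that $\tS'=\cJ'\cJ'^*+O(K_0/n_c)=\tS_0'+\Op(K_0^{-1/4})$.

By Eq.~(\ref{Phi}) the new Gram norm is $\prec K_0\delta_0^2$. Both forms of $\tR'$ therefore have operator norm $\prec K_0^{-1/4}$. The Gram bound and Eq.~(\ref{cons}) also give $\|\tR'\|_2\prec\sqrt{d_0}$, where $d_0=N\Gamma/K_0\gtrsim l$. Finally, Eq.~(\ref{eth}) for the real and imaginary parts of $\sigma$ gives $\|[Y-y]_{s'}\|_2\prec K_0^{-1/4}\sqrt{d_0}$.

We put $\omega=K_0^{-1/8}$ and fix $p\ge8$ with $N^{2/p}\le1/\omega$. We have shown that (A), (B) with $\delta=\omega$, and
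\be
\|\tR\|_p\prec\omega,\qquad\|\tR\|_2\prec h:=K^C\omega+d/\sqrt{d_0},\qquad\|[Y-y]_s\|_2\prec\omega\sqrt d\tag{C}
\ee
hold at the level with $d=d_0$. Here $K$ is the ratio of the later steps.

{\it Later steps.} Fix $b>0$ with $N^b\le1/\omega$. We go from $d_0$ to $d=N^b$ in $j$ steps of equal ratio $K$. The integer $j$ is independent of $l$ and so large that $K^C\le N^{b/(4p)}$ for all exponents $C$ below. Under (C) we may take $q=\omega+1/d\le2N^{-b}$, and
\be\label{split}
\tS=\tS_0+\tS_1,\qquad\|\tS_1\|\prec q .
\ee
We assume (A), (B) with $\delta=K^Cq$, and (C) at level $s$, and we prove them at level $s/K$.

We first show that Lemma 5 applies with $\Theta=1$. Write $T=T_0+T_1$ according to Eq.~(\ref{split}). The map $T_0$ has rank one and norm $\prec1$, and $T_0^2=sw\,\tau(G_s^2)\,T_0$. We have $\partial_\eta\tau(G_s)=i\tau(G_s^2)$ and $|\tau(G_s^3)|\prec\zeta^{-2}$. Condition (B) and a difference quotient with step $\zeta\sqrt\delta$ give $sw|\tau(G_s^2)|\prec\sqrt\delta$. Hence $\|T^2\|\prec\sqrt\delta+q$. Passing from the Hilbert--Schmidt norm to the operator norm of $\Delta$ costs a factor $\sqrt N$. For a fixed large $n$, the map $T^{2n}$ thus has norm at most $1/2$ with respect to the operator norm. Since $T$ itself has norm $\prec1$ in that sense, so has
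\[
(1-\theta T)^{-1}=(1-\theta^{2n}T^{2n})^{-1}\sum_{i<2n}\theta^iT^i .
\]
This gives (A), (B) and Eq.~(\ref{weg}).

Up to orthogonal rotations, $\tR'=K^{-1}(\Phi^{1/2})^{\otimes4}\tR$ and $[X]_{s'}=K^{-1}\Phi^{1/2}[X]_s\Phi^{1/2}$. By Eqs.~(\ref{Phi}) and (\ref{weg}), $\|[X]_{s'}\|_2^2\prec K^{-1}\|[X]_s\|_2^2$ for fixed $X$. This is the third part of (C).

For the second part we estimate $\mathcal F=(\tR,\hat\Phi^{\otimes4}\tR)$. Its derivatives have the form $\tr b_aX$ with $\|X\|_1\prec K^Ch^2$, so its fluctuation is $\prec K^C\sqrt q\,h^2\le h^2$. For the mean, we give the $i$th factor the Gaussian vector $\sqrt t\,\xi+\sqrt{1-t}\,\xi^{(i)}$, with independent $\xi^{(i)}$. At $t=0$ the mean is $\prec h^2$ by Eq.~(\ref{weg}). Its $t$--derivative is a sum of averages of terms $(\tR_1,\tS\,\tR_2)$. Here $\tS$ acts on two of the four indices, and $\tR_1,\tR_2$ arise from $\tR$ by applying matrices of norm $\prec K^C$ to single indices. The part $\tS_1$ contributes $\prec K^Cqh^2$. The part $\tS_0$ contracts two indices of $\tR$ with a matrix of Hilbert--Schmidt norm $\prec K^C\|\Lambda^{-1}\|_2$. Both forms of $\tR$ have operator norm $\prec\omega$, so this part contributes $\prec K^C\omega^2$ by Eq.~(\ref{cons}). Therefore
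\be
\|\tR'\|_2\prec K^{-1}\mathcal F^{1/2}\prec h/K+K^C\omega,
\ee
as required.

For the first part of (C), the bound $\|\Phi\|\prec K$ alone would lose a factor $K$. We recover it as follows. Let $Z\ge0$ be a fixed matrix on $\mathbb R^N\otimes\mathbb R^N$, and let $\tr_1$ be the partial trace over the first factor. We claim that
\be\label{thin}
\|Z^{1/2}(\hat\Phi\otimes1)Z^{1/2}\|_p\prec(1+K^Cq^{1/p})\|Z\|_p+K^C\big(d^{1/p-1}\|\tr_1Z\|_p\|Z\|_p\big)^{1/2}.
\ee
The mean has norm $\prec\|Z\|_p$ by Eq.~(\ref{weg}). By H\"older's inequality, the sums in Eq.~(\ref{Kh}) are bounded by terms $K^C\|Z\|_p\|(\tS\otimes{\rm id})(XZX^*)\|_p$, where $X$ acts on the first factor and $\|X\|\prec K$. The map $\tS_1\otimes{\rm id}$ has norm $\prec q$ for $p=2$. It has norm $\prec1$ for $p=\infty$, because $\tS$ and $\tS_0$ are completely positive and have norm $\prec1$ on the unit matrix. By Riesz--Thorin interpolation its norm is $\prec q^{2/p}$ for our $p$. For the other part,
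\[
0\le(\tS_0\otimes{\rm id})(XZX^*)\lesssim\|X\|^2N^{-1}\Lambda^{-1}\otimes\tr_1Z,\qquad N^{-1}\|\Lambda^{-1}\|_p\prec d^{1/p-1}.
\]
Concentration now proves Eq.~(\ref{thin}). It holds likewise with the two factors exchanged.

Take one form of $\tR$ and let $Z=|\tR|$. Since $-Z\le\tR\le Z$, the corresponding form of $\tR'$ has $p$--norm at most $K^{-1}\|(\Phi\otimes\Phi)^{1/2}Z(\Phi\otimes\Phi)^{1/2}\|_p$. Let $D$ be a power of $K$, to be fixed below, and let $P$ project onto the eigenvalues of $Z$ above $Dh/d$. Then
\[
\|Z(1-P)\|_p\prec Dh\,d^{2/p-1},\qquad\tr P\prec d^2/D^2 .
\]
Let $\Pi$, acting on the second factor, project onto the eigenvalues of $\tr_1P$ above $d/D$. Then $\tr\Pi\prec d/D$, and
\[
ZP\le2Z_1+2Z_2,\qquad Z_1=\Pi^\perp ZP\,\Pi^\perp,\qquad Z_2=\Pi ZP\,\Pi .
\]
The positive maps $X\mapsto P(1\otimes\Pi^\perp X\Pi^\perp)P$ and $X\mapsto X\otimes\Pi$ are contractions for the operator norm. For the trace norm their norms are $\prec d/D$. Interpolation and duality give
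\[
\|\tr_1Z_1\|_p+\|\tr_2Z_2\|_p\prec(d/D)^{1-1/p}\|Z\|_p .
\]
For $Z_1$ we use Eq.~(\ref{thin}) on the first factor and $\|\Phi\|\prec K$ on the second. For $Z_2$ we do the opposite. For $Z(1-P)$ we use $\|\Phi\|\prec K$ on both. Altogether,
\be
\|\tR'\|_p\prec\omega\,(1+K^Cq^{1/p}+K^CD^{-1/4})+KDh\,d^{2/p-1}.
\ee
We choose $D$ so that $K^CD^{-1/4}\le1$. The last term is at most $K^C(\omega d^{-1/2}+N^{2/p}d_0^{-1/2})$. This is $\lesssim\omega$, because $d\ge N^b$ and $d_0^{-1/2}\lesssim\omega^8$. Condition (C) is thus reproduced. The number of steps is fixed, so the factors hidden in $\prec$ do not accumulate to a power of $N$.

We collect what has been shown in this Section. For every sufficiently small $b>0$, conditions (A), (B) with $\delta=d^{-1/2}$, and (C) hold at the level with $d=N^b$. At that level we also have
\be\label{local}
(\Lambda^{-1})_{\mu\mu}\prec\frac1{|E_\mu-E|+\Gamma},\qquad|\tau((H-E-i\zeta)^{-1})-g|\prec d^{-1/2}.
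\ee
The first bound follows from Eq.~(\ref{weg}) with $\varrho=\Lambda^{-1/2}|\mu\rangle\langle\mu|\Lambda^{-1/2}$, applied in every step. The second is Lemma 5 with $s'=0$ and $\eta=\zeta$.

\section{Spectral Properties of EGOE($1+k$)}

{\it Eigenfunctions.} We use the above results for all $E$ in a grid of spacing $1/N$. Let $E$ be the grid point closest to $\lambda$, and let $\zeta=N^{b-1}$. By Lemma 4 and Eq.~(\ref{local}),
\[
|\psi_\mu|^2\le2\zeta\im\big((H-E-i\zeta)^{-1}\big)_{\mu\mu}\prec\zeta/(|E_\mu-E|+\Gamma).
\]
Since $b$ is arbitrary, this proves the first bound in Eq.~(\ref{eigf}) and the upper bound in the second. Now take $s=1$ and $z=E+i\Gamma$. Lemma 4 and $\psi=(\lambda-z)(H-z)^{-1}\psi$ give $\langle\psi|\Lambda|\psi\rangle\prec\Gamma$. Half of the weight of $\psi$ therefore lies on determinants with $|E_\mu-E|\le N^\epsilon\Gamma$. By Eq.~(\ref{count}) there are $\prec N^{1+\epsilon}\Gamma$ of these, and Schwarz's inequality gives the lower bound. This proves part (ii).

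{\it Replacement by a GOE matrix.} Fix $n$. We use two levels $s_1>s$, with $d_1=N^{b_1}\le\omega^{-1/2}$ and $d=N^b$, where $b=b_1/(4n+12)$. The number $y_0=y-wg$ is real by the choice of $w$. With independent copies $V'$ of $V$ and $W$ of the GOE we put
\be
H^\theta=H_s+\sqrt{\theta s}\,V'+\sqrt{(1-\theta)sw}\,W-(1-\theta)sy_0,\qquad G=(H^\theta-z)^{-1}.
\ee
Then $H^1$ has the law of $H$. Let $\chi_1,\dots,\chi_n$ be smooth functions of compact support, and put $F_i(u)=\chi_i(N(u-E))$ and $X_i=\tr F_i(H^\theta)$. By the Helffer--Sj\"ostrand formula, $F_i(H^\theta)=\int G\,d\nu_i(z)$. The measure $\nu_i$ is supported in $|z-E|\lesssim1/N$ and obeys $\int|N\im z|^{-3}|d\nu_i|\lesssim1/N$. Gaussian integration by parts gives
\be\label{interp}
\frac d{d\theta}\Ex\prod_iX_i=\sum_i\Ex\Big[\int s\tr\big(G(R(G)-y_0)G\big)d\nu_i\prod_{j\ne i}X_j\Big]+\sum_{i<i'}\Ex\Big[s\big(F_i'(H^\theta),R_{\rm cov}F'_{i'}(H^\theta)\big)\prod_{j\ne i,i'}X_j\Big],
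\ee
where $R_{\rm cov}$ is the covariance form and $\Ex$ is again the full average.

Lemma 4 applies at both levels, since the GOE part has $w\,\Ex W\Lambda_\eta^{-1}W\prec\Gamma$. At level $s$ it gives $\|\Lambda^{1/2}G\Lambda^{1/2}\|\prec d/|N\im z|$. Used at $z=E+i\zeta$, it also gives $|X_i|\prec d$. Moreover, $\|\Lambda^{1/2}F_i'(H^\theta)\Lambda^{1/2}\|_2\prec d^2\|\Lambda^{-1}\|_2/N\prec d^2$. By (C), the second sum in Eq.~(\ref{interp}) is $\prec\omega d^{n+2}$.

For the first sum we work at level $s_1$, with weight $\Lambda_1$, and write $G_1=G_{s_1}(0)$. Then
\[
R(G_1)-y_0=(S(G_1)-Y)+(Y-y)-w(\tau(G_1)-g)-wG_1^T/N .
\]
By (B) and (C), $\|[R(G_1)-y_0]_{s_1}\|\prec d_1^{-1/2}+\omega d_1^{1/2}$. The difference $G^{-1}-G_1^{-1}$ is a Gaussian matrix independent of $H_{s_1}$, plus a matrix of norm $\lesssim s_1\Gamma$. By Eq.~(\ref{cons}), and by $\tau(\Lambda_1^{-1})\prec1$ for its GOE part, we have $\|\Lambda_1^{-1/2}(G^{-1}-G_1^{-1})\Lambda_1^{-1/2}\|_2\prec d_1^{1/2}$. The resolvent identity, Lemma 4 and (C) then give $\|[R(G-G_1)]_{s_1}\|\prec\omega d_1^{3/2}/|N\im z|$. With Eq.~(\ref{comp}) we arrive at
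\[
\|[R(G)-y_0]_s\|\prec d_1^{-1/2}/|N\im z| .
\]
Since $\|\Lambda^{1/2}G^2\Lambda^{1/2}\|_1\prec Nd^2/|N\im z|^2$, the first sum is $\prec d^{n+1}d_1^{-1/2}$.

Both sums tend to zero. Sums of product test functions over at most $n$ distinct eigenvalues are polynomials in such $X_i$. Hence $H$ and $H^0=H_s+\sqrt t\,W-sy_0$, with $t=sw\asymp N^{b-1}$, have the same limiting $n$--level correlations at $E$.

{\it GOE statistics.} We use Theorem 2.2 of Landon, Sosoe and Yau~\cite{LSY}, which states the following. Let a fixed real symmetric matrix have norm at most a power of $N$. Let the imaginary part of its Stieltjes transform at $E'+i\eta$ lie between two positive constants for $|E'-E|\le\eta_1$ and $\eta_0\le\eta\le10$, where $\eta_0\ge N^{\epsilon-1}$ and $\eta_0,\eta_1\le N^{-\epsilon}$. Add $\sqrt t\,W$ with $N^\epsilon\eta_0\le t\le N^{-\epsilon}\eta_1^2$. Then at every energy within $\eta_1/2$ of $E$, the correlation functions agree with those of the GOE up to a negative power of $N$. Here they are rescaled by the density of the free convolution with the semicircle of variance $t$, and they are tested against smooth functions of compact support.

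We take $\eta_0=N^{b/2-1}$ and $\eta_1=N^{-1/4}$, and put $g_s(z)=\tau((H_s-z)^{-1})$. The matrix $H_s$ is itself a member of our ensemble, with coupling $U\sqrt{1-s}$, which obeys Eq.~(\ref{range}) with $\kappa/2$. For $b$ small enough, Eq.~(\ref{local}) therefore gives $\im g_s(E'+i\eta_0)=\pi\rho_m(E')+o(1)$ uniformly in a fixed neighborhood of $E$. The exceptional probability is smaller than every power of $N$. The Poisson formula extends the upper and lower bounds to all $\eta\in[\eta_0,10]$. It also shows that $\im g_s(z)\to\pi\rho_m(E)$ when $z\to E$ with $\im z\ge\eta_0$. The quoted theorem thus applies at the energy $E_*=E+sy_0$.

It remains to identify the density. It equals $\im g_s(z_*)/\pi$, where $z_*=E_*+tg_s(z_*)$ and $t\,\tau(|H_s-z_*|^{-2})\le1$~\cite{Bia97}. The inequality gives $|z_*-E_*|\le\sqrt t$. It also excludes $\im z_*<\eta_0$, since then $1\ge t\im g_s({\rm Re}\,z_*+i\eta_0)/\eta_0\gtrsim t/\eta_0$. The density therefore tends to $\rho_m(E)$. Correlation measures are positive, so the convergence extends to continuous test functions and is not affected by dilations that tend to one. This proves part (i). $\square$

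\section{A Special Case: Three Fermions}

The case $k=2$, $m=3$ is the smallest system with a two--body force and a spectator particle. It is the one discussed in Ref.~\cite{She97}. The matrix has about $l^6/72$ entries on and above the diagonal, but the interaction has only about $l^4/8$ independent elements. The two--body level spacing is of order $l^{-2}$, and the three--body spacing is of order $l^{-3}$. The Theorem covers $U=l^{-\gamma}$ for every $1<\gamma<2$ and all energies $|E|<1$, an interval that holds two thirds of the unperturbed levels. The levels are thus GOE--correlated on the three--body scale once $U$ exceeds the two--body spacing by any power of $l$.

The inverse participation ratio is $N^{-D_2+o(1)}$ with $D_2=(5-2\gamma)/3$. For general $k<m<2k$ and $k/2<\gamma<k$, Eq.~(\ref{eigf}) gives
\be
D_2=(m+k-2\gamma)/m .
\ee
This dimension lies strictly between $(m-k)/m$ and $1$. A fractional $D_2$, one of the signatures of criticality used in Ref.~\cite{Pap11}, therefore coexists here with exact GOE statistics, as it does in the Rosenzweig--Porter model~\cite{Kra15}.

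\section{Conclusions}

We have proved that fermions governed by a random mean field and a weak random $k$--body interaction have GOE statistics at fixed energy when $k<m<2k$. The result holds down to the exponent of the border predicted in Refs.~\cite{Abe90,She97,Jac97}. With the mean field included, Levitov's sum is of order $Ul^k$. In our range it diverges faster than $\ln N$, so the Theorem confirms the conclusion that Ref.~\cite{Pap11} draws from that criterion. It does so for non--degenerate orbitals, a case left open there, and without neglecting any correlations.

The particle number is fixed in our proof. The case $m\ge2k$, and with it the limit $m\to\infty$ at fixed $k$ considered in Ref.~\cite{Pap11}, is not covered, because the Gram norm $q$ is then no longer small. We have not treated couplings above the range~(\ref{range}) or the outer parts of the spectrum. Nor have we proved Poisson statistics for $U\ll l^{-k}$, so the sharpness of the border remains a prediction.

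\end{document}
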